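\documentclass[11pt,a4paper]{article}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{point}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\alph{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\BC}{\mathbb{C}_w}
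\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\FG}{\mathfrak{G}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fbar}{\overline{\BF}_q}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\dpl}{(\!(}
\newcommand{\dpr}{)\!)}
\newcommand{\dbl}{[\![}
\newcommand{\dbr}{]\!]}

\begin{document}

\title{The Crystalline Period Conjecture for Global $\FG$-Shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Arasteh Rad and Hartl uniformized the isogeny classes in moduli stacks of global $\FG$-shtukas by Rapoport-Zink spaces. We determine the transcendence properties of this uniformization. For a global $\FG$-shtuka over a global function field and a place of good reduction, we prove that the crystalline period isomorphism is Zariski dense in a torsor under the motivic Galois group. This is the analog of Grothendieck's period conjecture at such a place. For minuscule legs it follows that an algebraic point has algebraic period flags if and only if it has complex multiplication. Our theorem also covers Anderson $A$-motives, where it is the counterpart at the finite places $v$ of a theorem of Papanikolas. As applications we prove the algebraic independence of $v$-adic logarithms on Drinfeld modules with good reduction, and we find all algebraic relations between the $v$-adic zeta values of Goss at positive integers.
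\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Schneider, a point of the upper half plane and its $j$-invariant are both algebraic only if the point is imaginary quadratic. Cohen, Shiga and Wolfart \cite{Coh96,SW95} extended this to the moduli of abelian varieties. Both results are small cases of Grothendieck's period conjecture, which predicts that the periods of a motive generate a field whose transcendence degree is the dimension of the motivic Galois group. For the $p$-adic uniformization of Shimura varieties the corresponding conjectures go back to Andr\'e \cite{And95}; see also \cite{AF22}. In this article we prove their function field analog.

Let $C$ be a smooth projective geometrically irreducible curve over $\BF_q$ and let $\FG$ be a smooth affine group scheme over $C$ with connected fibers and reductive generic fiber. Arasteh Rad and Hartl \cite[Theorem~7.11]{AH21} uniformize the completion of the moduli stack of global $\FG$-shtukas along the isogeny class of a shtuka $\ul\CG_0$ over $\Fbar$ by a product of Rapoport-Zink spaces. To describe the algebraic points of this completion let $K$ be an algebraic closure of $\BF_q(\theta)$, let $w$ be a place of $K$, and let $\BC$ be the completion of $K$ at $w$. Consider a global $\FG$-shtuka $\ul\CG$ over $K$ with good reduction $\ul\CG_0$ at $w$, whose legs $s_1,\ldots,s_n\in C(K)$ are not defined over $\Fbar$ and reduce to different places of $C$. The quasi-isogeny that lifts $\ul\CG$ to the Rapoport-Zink spaces can be evaluated at each leg. This gives \emph{period isomorphisms}
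\begin{equation}\label{EqIntro}
\varpi_i\colon\;(s_i^*\sigma^*\CG_0)\times_K\BC\;\xrightarrow{\;\sim\;}\;(s_i^*\sigma^*\CG)\times_K\BC
\end{equation}
from the crystalline to the de Rham realization. Both sides are defined over $K$. On the left this is so because $\ul\CG_0$ is a global and not only a local shtuka.

Our main result is Theorem~\ref{ThmMain}. It says that the Zariski closure of $\varpi_i$ over $K$ is a torsor under the motivic Galois group $H$ of $\ul\CG$. In particular
\[
\trdeg_K K(\varpi_i)\;=\;\dim H
\]
for every leg and every such place $w$. If the legs are minuscule, the theorem also says that the images of $\ul\CG$ under the period morphisms are all algebraic if and only if $H$ is commutative. We make no assumption on the Newton points of $\ul\CG_0$, and we do not assume that $H$ is reductive.

We deduce this from Theorem~\ref{ThmPeriod} on isoshtukas, which also applies to Anderson $A$-motives. For a uniformizable $t$-motive, Papanikolas \cite{Pap08} proved that the periods at $\infty$ have transcendence degree $\dim H$. By Theorem~\ref{ThmAMotive} the crystalline periods at every finite place $v$ of good reduction have the same transcendence degree. In Theorem~\ref{ThmLog} we draw two concrete consequences. On a Drinfeld module with good reduction, $v$-adic logarithms of algebraic points are algebraically independent as soon as they are linearly independent over the endomorphisms. And the $v$-adic zeta values $\zeta_v(n)$, for $n$ divisible neither by $q-1$ nor by the characteristic, are algebraically independent. At the place $\infty$ the corresponding results are due to Papanikolas \cite{Pap08}, Chang and Papanikolas \cite{CP12}, and Chang and Yu \cite{CY07}.

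The proof rests on the following observation. The crystalline comparison isomorphism of Genestier and Lafforgue \cite{GL11} and Hartl and Kim \cite{HK20} lives on a punctured disc. For a global shtuka it is the restriction of the global quasi-isogeny used in \cite{AH21}, and therefore it is meromorphic on all of $C$ outside finitely many points; see Chapter~\ref{SectGoodRed}. For such functions we show in Chapter~\ref{SectCriterion} that linear independence is inherited by special values. In Chapter~\ref{SectGalois} we compute the relations between the functions themselves. Since the reduction is not a trivial object, this requires a Galois theory relative to the isoshtukas over $\Fbar$.

Let us explain what is owed to earlier work. Theorem~\ref{ThmCriterion} is a version for arbitrary curves and places of the criterion of Anderson, Brownawell and Papanikolas \cite{ABP04}, as refined by Chang \cite{Cha09}, and its proof follows their strategy. The passage from linear to algebraic independence is that of \cite{Pap08}. Expanding in a uniformizer of the base field is close to the use of Mahler's method by Denis \cite{Den06}. The closest predecessor of our theorem is the work of Chang, Wei and Yu \cite{CWY24}. They proved the algebraic independence of the crystalline periods of Carlitz motives with complex multiplication, and the idea of letting $v$ play the role of $\infty$ is theirs. The transcendence of single $v$-adic logarithms and zeta values was proved by Yu \cite{Yu91}, who also proved Schneider's theorem for Drinfeld modules at $\infty$ in \cite{Yu86}. Our results say nothing about places of bad reduction, or about the comparison between \'etale and de Rham realizations.

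\subsection*{Notation and Conventions}
We use the following notation.
\begin{tabbing}
$\BK:=\Frac(Q\otimes_{\BF_q}K)$\quad \=\kill
$\BF_q$ \> a finite field of characteristic $p$,\\[1mm]
$C$, $Q$ \> the curve from the introduction and its function field,\\[1mm]
$K$ \> an algebraic closure of $\BF_q(\theta)$,\\[1mm]
$w$ \> a non-trivial absolute value on $K$,\\[1mm]
$\CO_w\subset K$ \> its valuation ring, with residue field $\Fbar\subset\CO_w$,\\[1mm]
$\BC$ \> the completion of $K$ at $w$,\\[1mm]
$\BK_0:=Q\otimes_{\BF_q}\Fbar$ \> the function field of $C_{\Fbar}$,\\[1mm]
$\BK:=\Frac(Q\otimes_{\BF_q}K)$ \> the function field of $C_K$,\\[1mm]
$\CO_x\subset\BK$, $\Fm_x$ \> the local ring at a point $x\in C(K)$ and its maximal ideal.
\end{tabbing}
The automorphism $\sigma$ of $\BK$ is the identity on $Q$ and the $q$-th power map on $K$. It acts on $C(K)$ by raising coordinates to the $q$-th power, so that $\sigma(\CO_x)=\CO_{\sigma x}$. We call $x\in C(K)$ \emph{generic} if $x\notin C(\Fbar)$. In this case $\BK_0\subset\CO_x$, and the points $\sigma^jx$ for $j\in\mathbb{Z}$ are pairwise different. The absolute value $w$ extends to the \emph{Gau{\ss} norm} on $\BK$. Its valuation ring is the local ring of $C_{\CO_w}$ at the generic point of the special fiber, and its residue field is $\BK_0$.

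\section{A Criterion for Linear Independence}\label{SectCriterion}

\begin{definition}\label{DefB}
A \emph{coefficient field} is a finite extension $k\subset K$ of $\BF_q(\theta)$ which contains its residue field $\BF$ at $w$. Its completion is $k_w=\BF\dpl\pi\dpr$ for a uniformizer $\pi\in k$. For a non-empty finite set $\Sigma$ of closed points of $C$ we let $\CB(k,\Sigma)$ be the ring of rigid analytic functions on $(C\smallsetminus\Sigma)\times_{\BF_q}k_w$. It consists of the series
\[
\sum_{j\gg-\infty}a_j\pi^j\qquad\text{with}\quad a_j\in\Gamma(C\smallsetminus\Sigma,\CO_C)\otimes_{\BF_q}\BF
\]
for which the pole orders of $a_j$ are $o(j)$ as $j\to\infty$. We let $\CB$ be the union of the rings $\CB(k,\Sigma)$ and we set $\BL:=\Frac(\CB)$.
\end{definition}

The field $\BL$ contains $\BK$, and each of its elements lies in $\BK_0\dpl\pi\dpr$ for a suitable $k$. The rule $\sigma(\sum a_j\pi^j)=\sum\sigma(a_j)\pi^{qj}$ extends $\sigma$ to automorphisms of $\CB$ and $\BL$. They are surjective because $k^{1/q}$ is again a coefficient field. If $x\in C(K)$ is generic and $\varepsilon$ is a uniformizer of $\CO_x$, Laurent expansion embeds $\BL$ into $\BC\dpl\varepsilon\dpr$. A function $f\in\BL$ is regular at $x$ if and only if $\sigma f$ is regular at $\sigma x$, and then
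\begin{equation}\label{EqEval}
(\sigma f)(\sigma x)\;=\;f(x)^q.
\end{equation}

\begin{theorem}\label{ThmCriterion}
Let $\psi\in\CB^r$ be a column vector whose entries are linearly independent over $\BK$, and which satisfies $\psi=\Phi\cdot\sigma\psi$ with $\Phi\in\GL_r(\BK)$. Let $\xi\in C(K)$ be generic and assume that $\Phi\in\GL_r(\CO_{\sigma^{-j}\xi})$ for all $j\ge0$. Then the entries of $\psi(\xi)$ are linearly independent over $K$.
\end{theorem}

\begin{proof}
Assume that $\rho\cdot\psi(\xi)=0$ for a row vector $0\ne\rho\in K^r$. We choose $k$ and $\Sigma$ such that $\rho$, $\xi$ and $\Phi$ are defined over $k$ and $\psi\in\CB(k,\Sigma)^r$. If $\BF=\BF_{q^a}$ we replace $q$, $C$, $\sigma$, $\Phi$ by $q^a$, $C_\BF$, $\sigma^a$, $\Phi\cdot\sigma\Phi\cdots\sigma^{a-1}\Phi$. This preserves the hypotheses and the assertion. So $k$ is the function field of a smooth projective geometrically irreducible curve $Y$ over $\BF_q$, and $w$ is a rational point of $Y$. The point $\xi$ is a finite morphism $Y\to C$, and we may assume that $\nu:=\xi(w)\in C(\BF_q)$ lies in $\Sigma$. After multiplying $\psi$ by an element of $k^\times$ we have $\psi=\sum_{m\ge0}a_m\pi^m$. We fix a non-decreasing function $\beta\ge0$ with $\beta(m)=o(m)$ which bounds the pole orders of $a_m$. We write $\ord_\pi$ for the valuation on $Q\dpl\pi\dpr$. Below, $n$ is a large integer and $c_1,c_2,\ldots$ are positive constants independent of $n$.

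\medskip\noindent
1. We first propagate the relation. For a non-zero matrix $B=(b_{il})$ over $k$ let $h(B):=-\sum_{y\in Y}\deg(y)\min_{i,l}\ord_y(b_{il})$ be its height. It is invariant under scaling and subadditive on non-zero products, and $h(\sigma B)=q\,h(B)$. By hypothesis the matrices $(\sigma^i\Phi)(\xi)$ for $i\ge0$ are defined and invertible. Clearing denominators in $\Phi$ shows that for large $i$ their entries are, up to a common factor, of the form $\sum_lf_l(\xi)g_l^{q^i}$ with fixed $f_l\in Q$ and $g_l\in k$. So their heights are $O(q^i)$. For $0\le j<n$ we set
\[
\rho_j\;:=\;\sigma^j\bigl(\rho\cdot\Phi(\xi)\cdot(\sigma\Phi)(\xi)\cdots(\sigma^{n-j-1}\Phi)(\xi)\bigr)\;\in\;k^r\smallsetminus\{0\}.
\]
The functional equation and \eqref{EqEval} give
\begin{equation}\label{EqRhoJ}
\rho_j\cdot(\sigma^n\psi)(\sigma^j\xi)\;=\;0\qquad\text{and}\qquad h(\rho_j)\;\le\;c_1q^n.
\end{equation}

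\noindent
2. Let $D:=\lfloor(1-\frac1{2r})n\rfloor$. We claim that for a suitable integer $L>0$ and all large $n$ there is a row vector $P\ne0$ with $r$ entries in
\[
H^0\bigl(C,\CO(D\nu)\bigr)\otimes_{\BF_q}H^0\bigl(Y,\CO(Lq^nw)\bigr)
\]
such that $P(\sigma^j\xi)\in k\cdot\rho_j$ for $0\le j<n$. Indeed, the entries of $P(\sigma^j\xi)$ are global sections of $\CL_j:=\CO_Y(Lq^nw+Dq^j\xi^*\nu)$. Let $\CE_j$ be the quotient of $\CO_Y^r$ by the line subbundle spanned by $\rho_j$. It has rank $r-1$ and degree $h(\rho_j)$. The $j$-th condition says that the image of $P$ in $H^0(Y,\CE_j\otimes\CL_j)$ is zero. The bundle $\CE_j\otimes\CL_j$ contains $\CO_Y^{r-1}$, so its $h^0$ is at most the sum of its degree and its rank. Hence the number of $\BF_q$-linear conditions is at most
\[
\sum_{j<n}\bigl(c_1q^n+(r-1)(Lq^n+Dq^j\deg\xi+1)\bigr)\;\le\;\bigl((r-1)L+c_2\bigr)nq^n,
\]
where $c_2$ does not depend on $L$. By Riemann-Roch the number of unknowns is $\bigl((r-\frac12)L+o(1)\bigr)nq^n$. So every $L>2c_2$ will do. We fix $L$ and consider
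\[
F\;:=\;P\cdot\sigma^n\psi\;\in\;\CB(k,\Sigma).
\]
It is non-zero, because the entries of $\sigma^n\psi$ are linearly independent over $\BK$. By \eqref{EqRhoJ} it vanishes at the $n$ points $\sigma^j\xi$ with $0\le j<n$.

\medskip\noindent
3. Next we show that
\begin{equation}\label{EqLiouville}
\ord_\pi F\;\le\;c_3q^n.
\end{equation}
Let $S:=Q\otimes_{\BF_q}\Gamma(Y\smallsetminus\{w\},\CO_Y)$. A non-zero element of $S$ is a function on $Y_Q$ without poles outside $w$, and so it has $\ord_\pi\le0$. For $0\le i\le r$ we write $\sigma^i\psi=B_i\psi$ with $B_i\in\GL_r(\Frac S)$, and we choose $0\ne b\in S$ such that all $bB_i$ have entries in $S$. Then $\sigma^n(b)\,\sigma^iF=R_i\cdot\sigma^n\psi$ for the row vectors $R_i:=\sigma^i(P)\,\sigma^n(bB_i)$. Their entries lie in $S$ and have $\ord_\pi\ge-O(q^n)$. By Cramer's rule the $r+1$ vectors $R_i$ satisfy a non-trivial relation $\sum\alpha_iR_i=0$ whose non-zero coefficients are, up to sign, minors of size at most $r$. These satisfy $-c_3q^n\le\ord_\pi\alpha_i\le0$. In the sum $\sum\alpha_i\sigma^iF=0$ two non-zero terms have the same valuation. Thus $(q^i-q^{i'})\ord_\pi F=\ord_\pi\alpha_{i'}-\ord_\pi\alpha_i$ for some $i>i'$, and \eqref{EqLiouville} follows.

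\medskip\noindent
4. Finally we count the zeros of $F=\sum_jb_j\pi^j$. Only the $a_m$ with $m\le jq^{-n}+L$ contribute to $b_j$. So the pole order of $b_j$ is at most $D+\beta(jq^{-n}+L)$ at $\nu$, and at most $\beta(jq^{-n}+L)$ at the other points of $\Sigma$. Let $j_0:=\ord_\pi F$ and $i_0:=\ord_\nu b_{j_0}$. Since the divisor of $b_{j_0}$ has degree zero, \eqref{EqLiouville} implies $i_0\le c_4$.

Let $z\in Q$ be a uniformizer at $\nu$ and let $e:=\ord_\pi z(\xi)>0$. On the punctured residue disc of $\nu$ we expand $F=\sum_{i\in\mathbb{Z}}\gamma_iz^i$ with $\gamma_i\in k_w$. We call $i$ \emph{dominant} at $\lambda>0$ if it minimizes $\ord_\pi\gamma_i+i\lambda$. Since $\ord_\pi\gamma_i\ge j_0=\ord_\pi\gamma_{i_0}$ for all $i$, no index greater than $i_0$ is ever dominant. Let $i_1$ be dominant at $eq^n$. Our $n$ zeros $z(\xi)^{q^j}$ have valuations strictly between $0$ and $eq^n$. So the theory of Newton polygons gives
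\[
n\;\le\;i_0-i_1.
\]
Set $j_1:=\ord_\pi\gamma_{i_1}$ and $m:=j_1q^{-n}+L$. The monomial $z^{i_1}$ occurs in $b_{j_1}$, whence $-i_1\le D+\beta(m)$. From $j_1+i_1eq^n\le j_0+i_0eq^n$ we get $m\le c_5-ei_1\le c_5+en+e\beta(m)$. As $\beta(m)=o(m)$, this forces $m=O(n)$ and $\beta(m)=o(n)$. We conclude that $n\le c_4+D+o(n)$. For large $n$ this contradicts the choice of $D$.
\end{proof}

\section{Isoshtukas with Good Reduction}\label{SectGoodRed}

\begin{definition}
An \emph{isoshtuka} over one of the fields $\BK_0$, $\BK$, $\BL$ is a pair $M=(V,\tau)$ consisting of a finite dimensional vector space and a $\sigma$-linear bijection $\tau\colon V\to V$. If no field is mentioned we mean $\BK$. In a basis we write $\tau=\Phi\sigma$ with an invertible matrix $\Phi$. We call $M$ \emph{trivial} if it has a $\tau$-invariant basis, and \emph{constant} if it is isomorphic to the base change of an isoshtuka over $\BK_0$.
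\end{definition}

\begin{lemma}\label{LemmaConstant}
Base change of isoshtukas from $\BK_0$ to $\BK$ or to $\BL$ is fully faithful, and its essential image is closed under subquotients.
\end{lemma}

\begin{proof}
It suffices to show that a subspace $W\subset\BL^r$ which is stable under $\tau=\Phi_0\sigma$, with $\Phi_0\in\GL_r(\BK_0)$, is defined over $\BK_0$. Fullness follows by applying this to graphs. The reduced echelon basis of $W$ has entries in some $\BK_0\dpl\pi\dpr$. Then $W=\tau^jW$ is spanned by vectors with entries in $\BK_0\dpl\pi^{q^j}\dpr$. So the reduced echelon basis has entries in $\bigcap_j\BK_0\dpl\pi^{q^j}\dpr=\BK_0$.
\end{proof}

\begin{definition}\label{DefGoodRed}
Let $M=(V,\tau)$ be an isoshtuka.
\begin{enumerate}
\item
A \emph{model} of $M$ is a vector bundle $\CV$ on $C_K$ with generic fiber $V$. Its \emph{legs} are the finitely many points $x\in C(K)$ with $\tau(\CV_{\sigma^{-1}x})\ne\CV_x$. A generic point $\xi$ is \emph{regular} for $\CV$ if none of the points $\sigma^{-j}\xi$ with $j\ge0$ is a leg.
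\item
We say that $M$ has \emph{good reduction} at $w$ if it has a basis in which $\Phi$ and $\Phi^{-1}$ are integral for the Gau{\ss} norm. We let $\Phi_0\in\GL_r(\BK_0)$ be the residue class of $\Phi$, and we call $M_0=(V_0,\tau_0):=(\BK_0^r,\Phi_0\sigma)$ the \emph{reduction} of $M$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{PropDelta}
Let $M$ have good reduction and set
\[
\Delta_j\;:=\;\Phi\cdot\sigma\Phi\cdots\sigma^{j-1}\Phi\cdot\bigl(\Phi_0\cdot\sigma\Phi_0\cdots\sigma^{j-1}\Phi_0\bigr)^{-1}.
\]
\begin{enumerate}
\item\label{PropDelta_A}
The $\Delta_j$ converge for the Gau{\ss} norm to an isomorphism of isoshtukas $\Delta\colon M_0\otimes_{\BK_0}\BL\to M\otimes_\BK\BL$. There is an element $0\ne\Omega\in\CB$ with $\Omega/\sigma\Omega\in\BK$ such that $\Omega\Delta$ has entries in $\CB$.
\item\label{PropDelta_B}
If $\xi$ is regular for a model $\CV$, then $\Delta$ and $\Delta^{-1}$ are regular at $\xi$ with respect to the lattices $V_0\otimes_{\BK_0}\CO_\xi$ and $\CV_\xi$. So we obtain an isomorphism $\Delta(\xi)\colon V_0\otimes_{\BK_0,\xi}\BC\to\xi^*\CV\otimes_K\BC$. It is the limit of the $\Delta_j(\xi)$.
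\end{enumerate}
\end{proposition}

\begin{proof}
\ref{PropDelta_A} Let $\Phi$ be defined over the coefficient field $k$, and put $R:=\Gamma(C\smallsetminus\Sigma,\CO_C)\otimes_{\BF_q}(\CO_w\cap k)$. There is an $f\in R$ with reduction $f_0\ne0$ such that $f\Phi$ has entries in $R$. We enlarge $\Sigma$ so that $f_0$ and $\Phi_0$ are invertible over $R$, and we set $u:=f/f_0$ and $\Omega_j:=\prod_{i<j}\sigma^iu$. Then $u\equiv1$ and $u\Phi\equiv\Phi_0$ modulo $\pi$. Therefore the differences
\[
\Omega_{j+1}-\Omega_j\qquad\text{and}\qquad\Omega_{j+1}\Delta_{j+1}-\Omega_j\Delta_j
\]
are divisible by $\pi^{q^j}$, while their pole orders along $\Sigma$ are $O(j)$. It follows that $\Omega_j$ and $\Omega_j\Delta_j$ converge in $\CB(k,\Sigma)$. We call the limits $\Omega$ and $\Omega\Delta$. Then $\Omega=u\,\sigma\Omega$, and $\Delta\equiv1$ modulo $\pi$ is invertible. The equation $\Phi\,\sigma\Delta_j=\Delta_{j+1}\Phi_0$ gives $\tau\circ\Delta=\Delta\circ\tau_0$.

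\medskip\noindent
\ref{PropDelta_B} For all large $l$ the chosen basis of $V$ is a basis of $\CV$ at $\sigma^{-l}\xi$, and $u$ and $\det\Phi$ are units there. At these points the convergent products $\Omega=\prod_i\sigma^iu$ and $\det(\Omega\Delta)=\prod_i\sigma^i(u^r\det\Phi/\det\Phi_0)$ have no vanishing factor. So the assertion holds at $\sigma^{-l}\xi$ for large $l$. The equations $\Delta=\tau^l\Delta\tau_0^{-l}$ and $\Delta_{j+l}=\tau^l\Delta_j\tau_0^{-l}$ transport it to $\xi$.
\end{proof}

By Lemma~\ref{LemmaConstant} the pair $(M_0,\Delta)$ is independent of the chosen basis up to unique isomorphism.

\section{Galois Groups and Periods}\label{SectGalois}

The isoshtukas form a Tannakian category over $Q=\BK^\sigma$, and $\omega\colon(V,\tau)\mapsto V$ is a fiber functor over $\BK$. Our reference for Tannakian categories that need not be neutral is \cite{Del90}.

\begin{definition}\label{DefGalois}
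For an isoshtuka $M=(V,\tau)$ let $\langle M\rangle$ be the Tannakian subcategory generated by $M$. The \emph{motivic Galois group} of $M$ is the closed subgroup $H_M:=\Aut^\otimes(\omega|\langle M\rangle)$ of $\GL(V)$. If $M$ has good reduction, we set
\[
N_M\;:=\;\ker\bigl(H_{M\oplus(M_0\otimes\BK)}\longrightarrow H_{M_0\otimes\BK}\bigr).
\]
It acts faithfully on $V$, and so it is a closed normal subgroup of $H_M$.
\end{definition}

Any two fiber functors become isomorphic over a common field extension. Hence for a uniformizable $t$-motive $H_M$ is a form of the Galois group of \cite{Pap08}. Conjugation by $\tau$ identifies $\sigma^*H_M$ with $H_M$.

\begin{proposition}\label{PropFunctional}
Let $M$ have good reduction. The Zariski closure $Z$ of $\Delta$ in the $\BK$-scheme $\Isom(V_0\otimes\BK,V)$ is a torsor under $N_M$.
\end{proposition}

\begin{proof}
By Proposition~\ref{PropDelta} and Lemma~\ref{LemmaConstant} every object $X$ of $\langle M\oplus(M_0\otimes\BK)\rangle$ becomes constant over $\BL$. Moreover, the lemma gives an exact tensor functor $X\mapsto X_0$ to the isoshtukas over $\BK_0$, and a tensor isomorphism $\Delta_X\colon X_0\otimes\BL\to X\otimes\BL$. The latter is $\Delta$ on $M$ and the identity on $M_0\otimes\BK$. The isomorphisms from the fiber functor $X\mapsto X_0\otimes\BK$ to $\omega$ which are the identity on $M_0\otimes\BK$ form a closed subscheme $Z'$ of $\Isom(V_0\otimes\BK,V)$. It contains $\Delta$. So $Z\subset Z'$, and $Z'$ is an $N_M$-torsor with $Z'_\BL=N_{M,\BL}\cdot\Delta$.

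For the opposite inclusion fix $m\ge0$ and consider the isoshtuka $T:=\bigoplus_{j\le m}(M\otimes M_0^\vee)^{\otimes j}$ with the $\tau$-invariant element $y:=(\Delta^{\otimes j})_j\in T\otimes\BL$. The smallest $\BK$-subspace $W\subset T$ with $y\in W\otimes\BL$ is stable under $\tau$. Thus it is a subobject, and so it is stable under $N_M$. A polynomial over $\BK$ of degree at most $m$ that vanishes at $\Delta$ is given by a linear form on $T$ that vanishes at $y$, and hence on $W$. Therefore it vanishes at $g\Delta$ for every point $g$ of $N_M$ with values in an $\BL$-algebra. This proves $Z'\subset Z$.
\end{proof}

\begin{theorem}\label{ThmPeriod}
Let $M$ be an isoshtuka with good reduction at $w$ and let $\xi$ be regular for a model $\CV$ of $M$. Let $\CN\subset\GL(\CV_\xi)$ and $\CZ\subset\Isom(V_0\otimes\CO_\xi,\CV_\xi)$ be the flat closures of $N_M$ and $Z$ over $\CO_\xi$, and let $N_\xi$ and $Z_\xi$ be their special fibers.
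\begin{enumerate}
\item\label{ThmPeriod_A}
The Zariski closure of $\Delta(\xi)$ over $K$ is $Z_\xi$. That is, every algebraic relation between the entries of $\Delta(\xi)$ is the specialization of a relation between the entries of $\Delta$.
\item\label{ThmPeriod_B}
$Z_\xi$ is a torsor under $N_\xi$. The groups $N_\xi$ and $N_M$ are smooth and connected, and
\[
\trdeg_KK\bigl(\Delta(\xi)\bigr)\;=\;\dim N_\xi\;=\;\dim N_M.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{ThmPeriod_A} All the points $\xi_l:=\sigma^{-l}\xi$ for $l\ge0$ are regular. Write $\Delta$ as a matrix with respect to bases of $V_0$ and $\CV_{\xi_l}$, and let $R_l^m\subset\BL$ be the $\CO_{\xi_l}$-module spanned by the monomials of degree at most $m$ in its entries. We claim that evaluation at $\xi_l$ is an injective map
\begin{equation}\label{EqInjective}
R_l^m/\Fm_{\xi_l}R_l^m\;\longrightarrow\;\BC.
\end{equation}
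Since $\tau\Delta=\Delta\tau_0$ and $\xi_l$ is not a leg, we have $\sigma(R_{l+1}^m)=R_l^m$. So by \eqref{EqEval} the claims for $l$ and $l+1$ are equivalent, and for fixed $m$ we may take $l$ large.

Now use the basis of $V$ from Definition~\ref{DefGoodRed}. The $\BK$-span of the monomials of degree at most $m$ in the entries of $\Delta$ is stable under $\sigma$. Let $\psi$ be a vector of such monomials that is a basis of this span. For large $l$ it is a basis of $R_l^m$. By Proposition~\ref{PropDelta} the vector $\Omega^m\psi$ has entries in $\CB$ and satisfies $\Omega^m\psi=\Psi\cdot\sigma(\Omega^m\psi)$ for an invertible matrix $\Psi$ over $\BK$. This matrix is regular and invertible at $\xi_l$ for all large $l$. By Theorem~\ref{ThmCriterion} the entries of $\psi(\xi_l)$ are then linearly independent over $K$. This proves the claim.

The union $R:=\bigcup_mR_0^m$ is the $\CO_\xi$-algebra generated by the entries of $\Delta$, and $\CZ=\Spec R[1/\det\Delta]$. By \eqref{EqInjective} the kernel of the evaluation $R\to\BC$ is $\Fm_\xi R$. This is \ref{ThmPeriod_A}.

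\medskip\noindent
\ref{ThmPeriod_B} Flat closure commutes with the faithfully flat base change $\CO_\xi\to\BC\dbl\varepsilon\dbr$, and $\Delta$ is invertible over $\BC\dbl\varepsilon\dbr$. So over this ring we have $\CZ=\CN\cdot\Delta$ by Proposition~\ref{PropFunctional}. Hence $Z_\xi$ is an $N_\xi$-torsor. It is integral by \ref{ThmPeriod_A} and $K$ is algebraically closed, so $N_\xi$ is smooth and connected. The fibers of the flat group scheme $\CN$ have equal dimension, and this gives the transcendence degree. Finally, the same holds at the infinitely many points $\xi_l$. So $N_M$ is geometrically integral by \cite[IV$_3$, Th\'eor\`eme~9.7.7]{EGA}.
\end{proof}

For a constant isoshtuka $N_M$ is trivial, while $H_M$ need not be. In the cases of interest the two groups coincide. We call $M$ \emph{uniformizable} if it becomes trivial over the completion $\widehat\BK$ of $\BK$ for the Gau{\ss} norm of some non-trivial absolute value on $K$, which may differ from $w$. An $A$-motive that is uniformizable in Anderson's sense has this property at $\infty$, because $\widehat\BK$ contains the Tate algebra.

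\begin{proposition}\label{PropNH}
Let $M$ have good reduction at $w$. Then $N_M=H_M$ if
\begin{enumerate}
\item\label{PropNH_A} $M$ has a model all of whose legs are generic, or
\item\label{PropNH_B} the semi-simplification of $M$ is uniformizable.
\end{enumerate}
\end{proposition}

\begin{proof}
The kernel in Definition~\ref{DefGalois} makes sense for every fiber functor. So $N_M$ comes from a normal subgroup of the fundamental group of $\langle M\rangle$, and $H_M/N_M$ is the Galois group of the subcategory of objects $X$ on which $N_M$ acts trivially; see \cite[\S\,8]{Del90} and \cite[\S\,1]{Mil07}. For such an $X$ all points of the $N_M$-torsor $Z$ induce the same isomorphism $X_0\otimes\BK\to X$. So $\Delta_X$ is defined over $\BK$ and $X$ is constant. We must show that $X_0$ is trivial.

Choose a basis of $X_0$ and an integer $a$ such that the matrix of $\tau$ has entries in $Q\otimes\BF_{q^a}$. If $\Pi$ is the matrix of $\tau^a$, then $\Pi^j$ is the matrix of $\tau^{aj}$. It suffices to show that the eigenvalues of $\Pi$ lie in $\Fbar$. Indeed, in characteristic $p$ this implies that $\Pi$ has finite order, and then $X_0$ is trivial by Galois descent.

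In case \ref{PropNH_A} there are lattices $\CV_x$ for all $x\in C(\Fbar)$ with $\tau\CV_x=\CV_{\sigma x}$. This property passes to tensor constructions and subquotients, hence to $X$. Since $x$ has a finite orbit under $\sigma$, the powers of $\Pi$ have bounded pole order at $x$. So the eigenvalues of $\Pi$ are integral at all places, and they lie in $\Fbar$.

In case \ref{PropNH_B} every simple object of $\langle M\rangle$ is trivial over $\widehat\BK$. By Lemma~\ref{LemmaConstant} this applies to the base change of every simple subquotient $(\BK_0^d,\Phi_0\sigma)$ of $X_0$. A non-zero solution of $y=\Phi_0\,\sigma y$ in $\widehat\BK^d$ satisfies $\|y\|=\|y\|^q$. So it has norm $1$, and its residue class is a non-zero solution in $\BK_0^d$. Thus all simple subquotients of $X_0$ are trivial, and in a suitable basis $\Pi$ is unipotent.
\end{proof}

The linear part of Theorem~\ref{ThmPeriod} is an analog of the Hodge conjecture at the place $w$.

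\begin{corollary}
In the situation of Theorem~\ref{ThmPeriod} assume that $N_M=H_M$. A vector $y\in\xi^*\CV$ satisfies $\Delta(\xi)^{-1}y\in V_0\otimes_{\BK_0,\xi}K$ if and only if it is a $K$-linear combination of the values at $\xi$ of $\tau$-invariant elements of $V$.
\end{corollary}

\begin{proof}
By Theorem~\ref{ThmPeriod} the first condition says that $y$ is fixed by $N_\xi$. The invariants of $H_M$ in $V$ are $V^\tau\otimes_Q\BK$, and forming invariants commutes with specialization at all but finitely many points. So the assertion holds at $\sigma^{-l}\xi$ for large $l$. The map $\tau^l$ transports both conditions to $\xi$.
\end{proof}

\section{$A$-Motives, Logarithms and Zeta Values}\label{SectLog}

Let $\infty\in C$ be a closed point, let $A:=\Gamma(C\smallsetminus\{\infty\},\CO_C)$, and let $s\colon A\hookrightarrow\CO_w$ be an injective $\BF_q$-homomorphism, viewed as a generic point of $C$. Then $w$ lies above a finite place $v$ of $Q$. An \emph{$A$-motive with good reduction} is given by a finite locally free $A\otimes\CO_w$-module $\CV$ and an isomorphism $\tau$ from $\sigma^*\CV$ to $\CV$ outside the graph of $s$. Its generic fiber $M$ is an isoshtuka with good reduction. The only generic leg of the model $\sigma^*\CV$ of $\sigma^*M\cong M$ is $\sigma s$. So $s$ is regular for this model, and we obtain the \emph{crystalline period isomorphism}
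\[
\varpi_w\;:=\;(\sigma^*\Delta)(s)\colon\;\sigma^*V_0\otimes_{\BK_0,s}\BC\;\xrightarrow{\;\sim\;}\;s^*\sigma^*\CV\otimes\BC.
\]
It is the comparison isomorphism of \cite{GL11,HK20} between the crystalline and the de Rham realization. Indeed, the latter is defined in the same way from the unique Frobenius-equivariant lift of the identity. Theorem~\ref{ThmPeriod} and Proposition~\ref{PropNH}\ref{PropNH_B} give the following

\begin{theorem}\label{ThmAMotive}
Every $A$-motive $M$ over $K$ with good reduction at $w$ satisfies $\trdeg_KK(\varpi_w)=\dim N_M$. If $M$ is uniformizable, this number equals $\dim H_M$. In particular it is then independent of $w$.\qed
\end{theorem}

For the rest of this chapter let $A=\BF_q[t]$ and $s(t)=\theta$. We identify $v$ with a monic prime of $\BF_q[\theta]$. For $n\ge1$ the \emph{$v$-adic zeta value} of Goss is
\[
\zeta_v(n)\;:=\;\sum_{d\ge0}\;\Bigl(\;\sum_{a\text{ monic},\ \deg a=d,\ v\nmid a}a^{-n}\Bigr)\;\in\;\BF_q(\theta)_v.
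\]
It satisfies $\zeta_v(pn)=\zeta_v(n)^p$, and it vanishes if $q-1$ divides $n$; see \cite{Gos96}. By part \ref{ThmLog_B} of the next theorem there are no further relations.

\begin{theorem}\label{ThmLog}
\begin{enumerate}
\item\label{ThmLog_A}
Let $E$ be a Drinfeld $\BF_q[t]$-module over $\CO_w$, so that its leading coefficient is a unit. Let $\alpha_1,\ldots,\alpha_m\in K$ satisfy $|\alpha_i|_w<1$. If the logarithms $\Log_E(\alpha_i)\in\BC$ are linearly independent over the subfield $\End_K(E)\otimes_AQ$ of $K$, then they are algebraically independent over $K$.
\item\label{ThmLog_B}
The values $\zeta_v(n)$ for the integers $n\ge1$ divisible neither by $p$ nor by $q-1$ are algebraically independent over $K$.
\end{enumerate}
\end{theorem}

Before the proof we recall the dual $t$-motives of Anderson.

\begin{point}\label{PointDual}
Let $E$ be either a Drinfeld module of rank $r$ as in \ref{ThmLog_A}, or the tensor power $\mathbf{C}^{\otimes n}$ of the Carlitz module. On the latter $t$ acts by $(x_1,\ldots,x_n)\mapsto(\theta x_1+x_2,\ldots,\theta x_{n-1}+x_n,\theta x_n+x_1^q)$. In both cases let $d=\dim E$ and write the action of $t$ as $x\mapsto\sum_jA_j\sigma^j(x)$. Let $\CX(E):=\bigoplus_{j\ge0}\varsigma^jK^d$, where $\varsigma$ is a $\sigma^{-1}$-linear operator. We let $t$ act $K$-linearly and commuting with $\varsigma$ by
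\begin{equation}\label{EqTAction}
t\cdot x\;=\;\sum_j\varsigma^j\bigl(A_j\sigma^j(x)\bigr)\qquad\text{for }x\in K^d.
\end{equation}
Then $\CX(E)/\varsigma\CX(E)=\Lie E$, and we write $\partial$ for the projection to $\Lie E$. The $K[t]$-module $\CX(E)$ is free. For a Drinfeld module the $\varsigma^j(1)$ with $0\le j<r$ form a basis. For $\mathbf{C}^{\otimes n}$ the last standard basis vector $e_n$ is a basis, with $e_j=(t-\theta)^{n-j}e_n$ and $\varsigma e_n=(t-\theta)^ne_n$. In these bases $\varsigma$ has a matrix over $\CO_w[t]$ whose determinant is a unit times $(t-\theta)^d$.

So $X(E):=(\CX(E)\otimes_{K[t]}\BK,\,\tau:=\varsigma^{-1})$ is an isoshtuka with good reduction, and $\theta$ is a regular point. Its reduction is given by the same construction over $\Fbar$. The reduction has no non-zero $\tau$-invariant element, because $\varsigma-1$ is injective on $\bigoplus_j\varsigma^j\Fbar^{\,d}$. The isoshtuka $X(E)$ is uniformizable at $\infty$. For a Drinfeld module it is simple, and its endomorphism ring is $\End_K(E)\otimes_AQ$; see \cite[\S\,3]{CP12}. Over $K\dpl1/t\dpr$ it is isoclinic of slope $1/r$, respectively $n$.

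Let $\ell\colon\Lie E\to K$ be the last coordinate. Since $\ell\circ A_0=\theta\ell$, the map $\ell\circ\partial$ is a non-zero linear form on the fiber of $\CX(E)$ at $\theta$. We denote it by $\ell$ again.
\end{point}

\begin{proof}[Proof of Theorem~\ref{ThmLog}]
In case \ref{ThmLog_A} let $E_1=\ldots=E_m=E$. In case \ref{ThmLog_B} let $E_i=\mathbf{C}^{\otimes n_i}$ for pairwise different integers $n_1,\ldots,n_m$ as in the statement. By Anderson and Thakur \cite[Theorem~3.8.3]{AT90} there is a point $\alpha_i\in E_i(K)$ with $|\alpha_i|_w<1$ such that $\ell(\Log_{E_i}\alpha_i)\in\BF_q(\theta)^\times\cdot\zeta_v(n_i)$. By Yu \cite{Yu91} the value $\zeta_v(n_i)$ is not zero. In both cases we set $\lambda_i:=\ell(\Log_{E_i}\alpha_i)$.

Let $X:=\bigoplus_iX(E_i)$ and $\alpha:=(\alpha_i)_i\in X$. We define an extension $M:=X\oplus\BK$ of the unit object by $X$ through $\tau(x,c):=(\tau x+\sigma(c)\alpha,\sigma c)$. It has good reduction, and the reduction is split because $|\alpha_i|_w<1$. The last column of $\Delta_j$ is $(\sum_{l<j}\tau^l\alpha,1)$. So the last column $(y,1)$ of $\Delta$ satisfies $y=\alpha+\tau y$. By Proposition~\ref{PropDelta}\ref{PropDelta_B} and Lemma~\ref{LemmaLog} below, its components satisfy
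\[
\ell\bigl(y_i(\theta)\bigr)\;=\;\lambda_i.
\]
Let $U$ be the kernel of the surjection $H_M\to H_X$. It is a closed subgroup of the vector group $X$. By Theorem~\ref{ThmPeriod} and Proposition~\ref{PropNH}\ref{PropNH_B}, applied to $M$ and to $X$, the coordinates of $y(\theta)$ generate a field of transcendence degree $\dim U$ over the field of periods of $X$. So it suffices to prove that $U=X$.

The slope decomposition over $K\dpl1/t\dpr$ is functorial and compatible with tensor products; see \cite[Appendix~B]{Lau96}. After clearing denominators it defines a cocharacter $\gamma$ of $H_M$ over this field. The weights of $\gamma$ on $X$ are positive, and its weight zero space is spanned by a vector $e$ that lifts $1\in M/X$. The image of $\gamma$ in $H_X$ is central, because it is scalar in case \ref{ThmLog_A} and $H_X$ is commutative in case \ref{ThmLog_B}. Write the points of $H_M$ as pairs $(g,u)$, acting by $g$ on $X$ and by $e\mapsto e+u$. Conjugation by $\gamma(c)$ sends $(g,u)$ to $(g,\gamma(c)u)$. Letting $c\to0$ we see that $(g,0)$ is a point of $H_M$. Thus $H_M=U\rtimes H_X$ over $K\dpl1/t\dpr$, where the second factor fixes $e$. As $H_M$ is smooth, so is $U$. Moreover, $U$ is stable under $\gamma$.

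Assume that $U\ne X$. We construct a non-zero morphism $f\colon X\to X(E_j)$ with $f(U)=0$, for some $j$. In case \ref{ThmLog_A} the smooth subgroup $U$ is stable under scalars, so it is a linear subspace. It is stable under $\tau$, so it is a subobject. Since $X(E)$ is simple, $U$ is killed by some $0\ne f=(f_i)_i\in(\End_K(E)\otimes_AQ)^m$. In case \ref{ThmLog_B} a non-zero additive polynomial vanishes on $U$, and we may take it homogeneous for $\gamma$. The weights of the monomials $u_i^{p^l}$ are proportional to the integers $n_ip^l$, which are pairwise different. So the polynomial is a monomial. As $U$ is reduced, we may take for $f$ one of the projections.

The group $H_M$ fixes the image of $e$ in the pushout of $M$ along $f$. So the $H_M$-invariants form a trivial subobject that surjects onto the unit object, and the pushout splits. Hence there is a $y'\in X(E_j)$ with $y'=f(\alpha)+\tau y'$. The difference $f(y)-y'$ is a $\tau$-invariant element of $X(E_j)\otimes\BL$. By Lemma~\ref{LemmaConstant} it comes from the reduction, so it is zero by \ref{PointDual}. Now $y'':=\tau y'$ satisfies $\varsigma y''=y''+f(\alpha)$, and $f(\alpha)$ has no poles at generic points. If $y''$ had a pole at a generic point $x$, then so would $\varsigma y''$, and $y''$ would have a pole at $\sigma x$. This would produce infinitely many poles. So $y''$ is regular at $\sigma\theta$, and $\partial(y')=\partial(\varsigma y'')=0$. We conclude that $\ell\bigl(f(y)(\theta)\bigr)=0$. This reads $\sum_if_i\lambda_i=0$ in case \ref{ThmLog_A} and $\lambda_j=0$ in case \ref{ThmLog_B}. Both are contradictions.
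\end{proof}

The following formula is known. For $\mathbf{C}^{\otimes n}$ it goes back to \cite{AT90}, and general versions appear in work of Angl\`es, Ngo Dac and Tavares Ribeiro, and of Green.

\begin{lemma}\label{LemmaLog}
In the situation of \ref{PointDual} write $\Log_E(x)=\sum_lP_l\,\sigma^l(x)$. Then $P_l\,\sigma^l(x)=\partial(\tau^lx)$ for all $x\in K^d$.
\end{lemma}

\begin{proof}
The element $\tau^lx$ is regular at $\theta$, and $x\mapsto\partial(\tau^lx)$ is $\sigma^l$-linear. Let $P'_l$ be its matrix, so that $P'_0=1$. We apply $\partial\circ\tau^l$ to \eqref{EqTAction}. The terms with $j>l$ are killed, and we get $A_0P'_l=\sum_{j\le l}P'_{l-j}\,\sigma^{l-j}(A_j)$. This is the recursion that characterizes the coefficients of $\Log_E$.
\end{proof}

\section{The Transcendence Theorem for Global $\FG$-Shtukas}\label{SectMain}

Let $\FG$ be as in the introduction.

\begin{point}\label{PointSetup}
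Let $\ul\CG=(\CG,s_1,\ldots,s_n,\tau)$ be a global $\FG$-shtuka over $\CO_w$. So $\CG$ is a $\FG$-torsor on $C_{\CO_w}$, and $\tau$ is an isomorphism from $\sigma^*\CG$ to $\CG$ away from the graphs of the $s_i$. We assume that the $s_i\in C(K)$ are generic and reduce to pairwise different places $\nu_i$. Then
\begin{equation}\label{EqOrbits}
\sigma^js_i\ \text{ is not a leg for }j\ne0.
\end{equation}
Let $\ul\CG_0$ be the special fiber. We choose a faithful representation of $\FG$ on a vector bundle, see \cite[Proposition~2.2]{AH21}. It turns $\ul\CG$ into an isoshtuka $M$ with good reduction and with a model $\CV$. The category $\langle M\rangle$ does not depend on this choice. We call $H:=H_M\subset\Aut(\CG)_\BK$ the \emph{motivic Galois group} of $\ul\CG$. We say that $\ul\CG$ has \emph{complex multiplication} if $H$ is commutative.

Let $\ul\CG$ be defined over a coefficient field with uniformizer $\pi$. Modulo $\pi^{q^j}$ we have $\sigma^{j*}\CG=\sigma^{j*}\CG_0$, and the matrix $\Delta_j$ of Proposition~\ref{PropDelta} describes the quasi-isogeny $\tau^j\circ\tau_0^{-j}\colon\ul\CG_0\to\ul\CG$. This is the unique lift of the identity given by rigidity \cite[Proposition~5.9]{AH14}. In particular $\Delta$ is an isomorphism of $\FG$-torsors. The germs of $\Delta^{-1}$ at the places $\nu_i$ define a point of the product of Rapoport-Zink spaces, which the uniformization morphism sends to $\ul\CG$; see \cite[Theorem~5.3 and Remark~5.4]{AH21}. By \eqref{EqOrbits} the point $s_i$ is regular for $\sigma^*\CV$. We define the period isomorphism \eqref{EqIntro} as $\varpi_i:=(\sigma^*\Delta)(s_i)$. Replacing $\ul\CG_0$ by an isogenous shtuka changes $\varpi_i$ only by an isomorphism defined over $K$.
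\end{point}

\begin{point}\label{PointFlag}
Let $\CA:=\Aut(\CG)$ and $\CA':=\sigma^*\CA$, viewed as group schemes over $C_K$. Let $\CH\subset\CA$ be the flat closure of $H$, let $\CH':=\sigma^*\CH\subset\CA'$, and let $H_i$ be the fiber of $\CH'$ at $s_i$. Over the completion $K\dbl\varepsilon\dbr$ of $\CO_{s_i}$ the group $\FG$ is split reductive. By the Cartan decomposition we can trivialize both torsors so that $\tau=\mu_i(\varepsilon)$ for a cocharacter $\mu_i$. The image of
\[
\CA'(K\dbl\varepsilon\dbr)\;\cap\;\tau^{-1}\CA(K\dbl\varepsilon\dbr)\,\tau
\]
in the fiber of $\CA'$ at $s_i$ is the parabolic subgroup $P_i$ on whose Lie algebra $\mu_i$ has non-negative weights. It defines the Hodge filtration. The \emph{period flag} $\varpi_i^{-1}(P_i)$ is a $\BC$-valued point of the flag variety of $s_i^*\sigma^*\CG_0$, and this variety is defined over $K$. For minuscule $\mu_i$ the period flag is the value at $\ul\CG$ of the period morphism of the $i$-th Rapoport-Zink space; compare \cite{HV23}.
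\end{point}

\begin{theorem}\label{ThmMain}
In the situation of \ref{PointSetup} and \ref{PointFlag} the following hold.
\begin{enumerate}
\item\label{ThmMain_A}
The groups $H$ and $H_i$ are smooth and connected. The Zariski closure of $\varpi_i$ over $K$ is a torsor under $H_i$, and $\trdeg_KK(\varpi_i)=\dim H$.
\item\label{ThmMain_B}
The coordinates of the $i$-th period flag generate a field of transcendence degree $\dim H_i-\dim(H_i\cap P_i)$ over $K$. This flag is defined over $K$ if and only if $H_i\subset P_i$.
\item\label{ThmMain_C}
Assume that all $\mu_i$ are minuscule. Then all $n$ period flags are defined over $K$ if and only if $\ul\CG$ has complex multiplication.
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{ThmMain_A} This is Theorem~\ref{ThmPeriod} for the model $\sigma^*\CV$ and the point $s_i$, combined with Proposition~\ref{PropNH}\ref{PropNH_A}.

\medskip\noindent
\ref{ThmMain_B} By \ref{ThmMain_A} the period flag is the image of the generic point of an $H_i$-torsor under the $K$-morphism $z\mapsto z^{-1}(P_i)$. The non-empty fibers of this morphism are the orbits of $H_i\cap P_i$.

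\medskip\noindent
\ref{ThmMain_C} Assume first that $H_i\subset P_i$ for all $i$. We claim that conjugation by $\tau$ extends to a morphism $\CH'\to\CH$ over all of $C_K$. This has to be checked only over $K\dbl\varepsilon\dbr$ at each $s_i$. Let $U_i^-$ be the unipotent radical of the parabolic opposite to $P_i$. An open neighborhood of the special fiber of $\CH'$ maps to the big cell $U_i^-\times P_i$. Since $H_i\subset P_i$, its root coordinates in $U_i^-$ are divisible by $\varepsilon$. Conjugation by $\mu_i(\varepsilon)$ is integral on $P_i$, and it divides those coordinates by $\varepsilon$ because $\mu_i$ is minuscule. So we obtain a morphism $\CH'\to\CA$. It factors through $\CH$ by flatness, and the claim is proved.

Let $\mathcal{I}$ be the augmentation ideal of $\CH$, and let $\CE_m$ be the quotient of $\CO_\CH/\mathcal{I}^m$ by its torsion. The claim gives a map $\CE_m\to\sigma^*\CE_m$ of vector bundles on $C_K$ which is generically bijective. Both bundles have the same degree, so it is an isomorphism. By Drinfeld \cite[Proposition~1.1]{Dri87} the bundle $\CE_m$ with this isomorphism descends to $C$. Its generic fiber is an object of $\langle M\rangle$ on which $H$ acts by conjugation, and we have just shown that this object is trivial. So $H$ acts trivially by conjugation on all infinitesimal neighborhoods of its unit element. Since $H$ is smooth and connected, it is commutative.

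Conversely let $H$ be commutative. With the action by conjugation, its coordinate ring $\CO(H)$ is a union of trivial objects of $\langle M\rangle$. So $\CO(H)=B\otimes_Q\BK$ for the finitely generated $Q$-algebra $B:=\CO(H)^\tau$. For a generic point $x$ let $B_x\subset\CO(H)$ be the coordinate ring of $\CH$ over $\CO_x$. We have $B_x=B\otimes_Q\CO_x$ for all but finitely many $x$. Moreover, $\tau(B\otimes\CO_{\sigma^{-1}x})=B\otimes\CO_x$ for all $x$, and $\tau(B_{\sigma^{-1}x})=B_x$ if $x$ is not a leg. By \eqref{EqOrbits} we can move along the $\sigma$-orbit of $s_i$ from either end. This shows that $B_x=B\otimes\CO_x$ for both $x=s_i$ and $x=\sigma^{-1}s_i$. Hence $\tau(B_{\sigma^{-1}s_i})=B_{s_i}$, that is, conjugation by $\tau$ is an isomorphism $\CH'\to\CH$ at $s_i$. As $\CH'$ is smooth over $\CO_{s_i}$, every point of $H_i(K)$ lifts to $\CH'(K\dbl\varepsilon\dbr)$. By the description of $P_i$ in \ref{PointFlag} it therefore lies in $P_i$. So $H_i\subset P_i$, and we conclude by \ref{ThmMain_B}.
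\end{proof}

\begin{remark}
Theorem~\ref{ThmPeriod} also describes the relations between the periods at different legs. After enlarging $\BF_q$, the point $(s_1,\ldots,s_n)$ is a generic point of a geometrically irreducible curve in $C^n$. Let $C'$ be its normalization, and let $M'$ be the direct sum of the pullbacks of $\sigma^*M$ under the $n$ projections $C'\to C$. This is an isoshtuka for the curve $C'$ with good reduction. Our point is regular for it by \eqref{EqOrbits}, and the value of $\Delta$ there is $\varpi_1\oplus\ldots\oplus\varpi_n$. Hence $\trdeg_KK(\varpi_1,\ldots,\varpi_n)=\dim H_{M'}$.
\end{remark}

\begin{thebibliography}{CWY24}

\bibitem[AF22]{AF22} G.~Ancona, D.~Fr\u{a}\c{t}il\u{a}: \emph{Algebraic classes in mixed characteristic and Andr\'e's $p$-adic periods}, preprint 2022.

\bibitem[ABP04]{ABP04} G.~Anderson, D.~Brownawell, M.~Papanikolas: \emph{Determination of the algebraic relations among special $\Gamma$-values in positive characteristic}, Ann.\ of Math.\ {\bfseries 160} (2004), 237--313.

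\bibitem[AT90]{AT90} G.~Anderson, D.~Thakur: \emph{Tensor powers of the Carlitz module and zeta values}, Ann.\ of Math.\ {\bfseries 132} (1990), 159--191.

\bibitem[And95]{And95} Y.~Andr\'e: \emph{Th\'eorie des motifs et interpr\'etation g\'eom\'etrique des valeurs $p$-adiques de $G$-fonctions}, in Number Theory (Paris 1992--93), London Math.\ Soc.\ Lecture Note Ser.\ {\bfseries 215}, Cambridge University Press 1995.

\bibitem[AH14]{AH14} E.~Arasteh Rad, U.~Hartl: \emph{Local $\mathbb{P}$-shtukas and their relation to global $\FG$-shtukas}, M\"unster J.\ Math.\ {\bfseries 7} (2014), 623--670.

\bibitem[AH21]{AH21} E.~Arasteh Rad, U.~Hartl: \emph{Uniformizing the moduli stacks of global $\FG$-shtukas}, Int.\ Math.\ Res.\ Not.\ (2021); arXiv:1302.6351.

\bibitem[Cha09]{Cha09} C.-Y.~Chang: \emph{A note on a refined version of Anderson-Brownawell-Papanikolas criterion}, J.\ Number Theory {\bfseries 129} (2009), 729--738.

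\bibitem[CP12]{CP12} C.-Y.~Chang, M.~Papanikolas: \emph{Algebraic independence of periods and logarithms of Drinfeld modules}, J.\ Amer.\ Math.\ Soc.\ {\bfseries 25} (2012), 123--150.

\bibitem[CWY24]{CWY24} C.-Y.~Chang, F.-T.~Wei, J.~Yu: \emph{$v$-adic periods of Carlitz motives and Chowla-Selberg formula revisited}, preprint 2024.

\bibitem[CY07]{CY07} C.-Y.~Chang, J.~Yu: \emph{Determination of algebraic relations among special zeta values in positive characteristic}, Adv.\ Math.\ {\bfseries 216} (2007), 321--345.

\bibitem[Coh96]{Coh96} P.~B.~Cohen: \emph{Humbert surfaces and transcendence properties of automorphic functions}, Rocky Mountain J.\ Math.\ {\bfseries 26} (1996), 987--1001.

\bibitem[Del90]{Del90} P.~Deligne: \emph{Cat\'egories tannakiennes}, in The Grothendieck Festschrift II, Birkh\"auser 1990, 111--195.

\bibitem[Den06]{Den06} L.~Denis: \emph{Ind\'ependance alg\'ebrique de logarithmes en caract\'eristique $p$}, Bull.\ Austral.\ Math.\ Soc.\ {\bfseries 74} (2006), 461--470.

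\bibitem[Dri87]{Dri87} V.~Drinfeld: \emph{Varieties of modules of $F$-sheaves}, Funct.\ Anal.\ Appl.\ {\bfseries 21} (1987), 107--122.

\bibitem[EGA]{EGA} A.~Grothendieck: \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique}, Publ.\ Math.\ IH\'ES, 1960--1967.

\bibitem[GL11]{GL11} A.~Genestier, V.~Lafforgue: \emph{Th\'eorie de Fontaine en \'egales caract\'eristiques}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ {\bfseries 44} (2011), 263--360.

\bibitem[Gos96]{Gos96} D.~Goss: \emph{Basic Structures of Function Field Arithmetic}, Springer 1996.

\bibitem[HK20]{HK20} U.~Hartl, W.~Kim: \emph{Local shtukas, Hodge-Pink structures and Galois representations}, in $t$-Motives: Hodge Structures, Transcendence and Other Motivic Aspects, European Math.\ Soc.\ 2020.

\bibitem[HV23]{HV23} U.~Hartl, E.~Viehmann: \emph{The generic fibre of moduli spaces of bounded local $G$-shtukas}, J.\ Inst.\ Math.\ Jussieu {\bfseries 22} (2023).

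\bibitem[Lau96]{Lau96} G.~Laumon: \emph{Cohomology of Drinfeld Modular Varieties I}, Cambridge University Press 1996.

\bibitem[Mil07]{Mil07} J.~Milne: \emph{Quotients of Tannakian categories}, Theory Appl.\ Categ.\ {\bfseries 18} (2007), 654--664.

\bibitem[Pap08]{Pap08} M.~Papanikolas: \emph{Tannakian duality for Anderson-Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent.\ Math.\ {\bfseries 171} (2008), 123--174.

\bibitem[SW95]{SW95} H.~Shiga, J.~Wolfart: \emph{Criteria for complex multiplication and transcendence properties of automorphic functions}, J.\ Reine Angew.\ Math.\ {\bfseries 463} (1995), 1--25.

\bibitem[Yu86]{Yu86} J.~Yu: \emph{Transcendence and Drinfeld modules}, Invent.\ Math.\ {\bfseries 83} (1986), 507--517.

\bibitem[Yu91]{Yu91} J.~Yu: \emph{Transcendence and special zeta values in characteristic $p$}, Ann.\ of Math.\ {\bfseries 134} (1991), 1--23.

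\end{thebibliography}

\end{document}
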